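\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Rigidity and factorization of CR-immersions]{Rigidity and factorization of CR-immersions into spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a connected smooth CR-hypersurface of dimension $2n+1\ge5$ with a linearly full CR-immersion $f$ of codimension $\mu<n$ into a sphere. We prove that every CR-immersion of $M$ into a sphere of codimension $d<n+\mu$ is equivalent to $f$. The range obtained by Ebenfelt, Huang and Zaitsev is $d<n-\mu$. Our bound is optimal for every $\mu<n$, and the statement fails for $\mu=n$. We also classify all CR-immersions of $M$ with $d\le2n-2$. For small $\mu$, we show that all immersions up to a codimension of order $n^{3/2}$ are compositions of $f$ with rational proper maps between balls.
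\end{abstract}

\maketitle

\section{Introduction}

Consider an irreducible complex-analytic variety of dimension $n+1$ in $\C^{n+d+1}$ which crosses the unit sphere transversally at a regular point. Near that point the intersection, called the \emph{link}, is a CR-manifold of hypersurface type (a \emph{CR-hypersurface}) of dimension $2n+1$. Ebenfelt, Huang and Zaitsev \cite{EHZ1} showed that for $d<n/2$ the variety can be recovered, up to automorphisms of the ball, from the local CR-structure of its link. They deduced this from their main theorem: two CR-immersions of a connected CR-hypersurface into the same sphere, of codimension $d<n/2$, differ by an automorphism.

Throughout, $M$ is a connected smooth ($\mathcal C^\infty$) CR-hypersurface of dimension $2n+1$, with $n\ge2$. An \emph{immersion of codimension $d$} is a smooth CR-immersion of $M$ into the unit sphere of $\C^{n+d+1}$. It is \emph{full} if its image lies in no complex affine hyperplane. Two maps into spheres or balls are \emph{equivalent} if, after zero components are appended, they differ by an automorphism of the target. When the targets agree, no zeros need be appended. Every immersion is equivalent to a full one. We study the following question.

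\medskip
\noindent (Q) \emph{Given a full immersion $f$ of codimension $\mu$, up to which codimension is $f$ the only immersion of $M$, and how do the next ones arise?}
\medskip

New immersions are obtained by composing $f$ with proper maps between balls.

\begin{Ex}\label{ex-W}
D'Angelo's maps \cite{D},
$$W_\theta(Z)=(Z_1,\dots,Z_{N-1},\,Z_N\cos\theta,\,Z_1Z_N\sin\theta,\dots,Z_N^2\sin\theta),$$
send the unit ball $\B^N\subset\C^N$ properly into $\B^{2N}$. They join the linear embedding ($\theta=0$) to the Whitney map ($\theta=\pi/2$). Let
$$f(z,w)=(z_1,z_1w,\dots,z_1w^\mu,z_2,\dots,z_n,w),\qquad M=\{\|f\|=1\}\subset\C^{n+1}.$$
Then $f$ is full of codimension $\mu$. The nonzero components of $W_{\pi/2}\circ f$ are monomials, and $2n+\mu+1$ of them are distinct. So $M$ also has a full immersion of codimension $n+\mu$, which is not equivalent to $f$.
\end{Ex}

When $\mu=0$, the map $f$ is the only immersion in codimension $d<n$, by work of Webster \cite{We}, Faran \cite{Fa} and Huang \cite{Hu}. For general $\mu$, the best published result known to us gives uniqueness for $d<n-\mu$; see \cite{EHZ1,EHZ2} and the formulation in \cite[Theorem 1]{EM}. In the first case outside that range, $n=2$ and $\mu=d=1$, Ebenfelt and Minor \cite{EM} proved that there are at most two equivalence classes.

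Our main result shows that the range of uniqueness in fact grows with $\mu$.

\begin{Thm}\label{main}
Suppose that $M$ has a full immersion $f$ of codimension $\mu<n$. Then every immersion of $M$ of codimension $d<n+\mu$ is equivalent to $f$. In particular, two immersions of the same codimension $d<n+\mu$ differ by an automorphism of the sphere.
\end{Thm}

Both inequalities are optimal. By Example~\ref{ex-W}, the conclusion can fail at $d=n+\mu$ for every $\mu$. For every $n\ge 2$, Example~\ref{ex-ell} gives a hypersurface which has no immersion of codimension less than $n$, but has a continuous family of inequivalent immersions of codimension $n$.

An open piece of a link is a uniqueness set for holomorphic functions on the variety. Hence we obtain the following.

\begin{Cor}
Let $\mathcal X,\mathcal X'\subset\C^{n+d+1}$ be irreducible analytic varieties of dimension $n+1$, and let $n+\mu+1$ be the dimension of the affine span of $\mathcal X$. Assume that $\mu<n$ and $d<n+\mu$. Then every local CR-equivalence between their links is induced by an automorphism of the ball, which maps the corresponding germ of $\mathcal X$ onto that of $\mathcal X'$.
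\end{Cor}

Theorem~\ref{main} is proved in \S\ref{sec-proofs}, together with the results of the next section, which address the second half of (Q).

\section{Further results}

In this section $f$ is a full immersion of codimension $\mu$, and $N=n+\mu+1$. Up to codimension $2n-2$, the construction in Example~\ref{ex-W} produces all immersions.

\begin{Thm}\label{class}
If $\mu<n$, then every immersion of $M$ of codimension $d\le2n-2$ is equivalent to $W_\theta\circ\tau\circ f$ for some $\theta\in[0,\pi/2]$ and some automorphism $\tau$ of $\B^N$.
\end{Thm}

For $\mu=0$ this is due to Huang and Ji \cite{HJ}, Hamada \cite{Ha}, and Huang, Ji and Xu \cite{HJX}. The statement is false for $d=2n-1$ (Example~\ref{ex-more}). When $\mu$ is smaller, much larger codimensions can be treated.

\begin{Thm}\label{factor}
Let $k\ge1$ satisfy $k\mu+k(k+1)/2\le n$, and let $g$ be an immersion of $M$ of codimension $d<(k+1)(n-k)$. Then there are $j\in\{0,\dots,k\}$ and a rational proper map $\Phi\colon\B^N\to\B^{(j+1)N}$ of degree at most $j+1$ such that $g$ is equivalent to $\Phi\circ f$. If $g$ is full, then moreover
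\begin{equation}\label{range}
jn+\mu-\tfrac12j(j-1)\le d\le j(n+1)+(j+1)\mu.
\end{equation}
\end{Thm}

We do not know the optimal range of $d$ in Theorem~\ref{factor}. For fixed $\mu$ the theorem reaches order $n^{3/2}$, while factorization can fail at order $n^2$ (Example~\ref{ex-more}).

\begin{Cor}\label{gaps}
If $\mu\ge1$ and $k\ge1$, then $M$ has no full immersion whose codimension satisfies
$$(k-1)(n+1)+k\mu<d<kn-\tfrac12k(k-1).$$
\end{Cor}

For $\mu=0$ these are the intervals of the Huang--Ji--Yin gap conjecture (see \cite{HJY}), a proof of which appears in the recent preprint of Wang, Yue and Zhou \cite{WYZ}. We do not use that work. Ebenfelt \cite{E} obtained related bounds for the affine span of an immersion in terms of its degeneracy.

We now outline the argument. For a second immersion $g$ we study the quotient
$$A=\frac{\|g\|^2-1}{\|f\|^2-1}.$$
In \S\ref{sec-prelim} we restrict its Taylor series to a formal Segre variety. In \S\ref{sec-rank} we show that the restriction has finite rank when $\mu<n$, whatever the value of $d$. The restriction therefore defines a projective variety. In \S\S\ref{sec-var}--\ref{sec-limit} we use this variety to show that the restriction is a short sum of squares. In \S\ref{sec-proofs} we deduce the same for $A$ and construct $\Phi$. The examples are in \S\ref{sec-ex}.

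Several ideas are borrowed. Hermitian identities between defining functions are central to \cite{Hu,EHZ2}. Estimating dimensions by mutually orthogonal subvarieties is the method of Gao and Ng \cite{GN}, which we combine with a tangent space argument in the manner of Terracini. The monomial count in Lemma~\ref{count} is a Macaulay-type estimate as in \cite{GH}. The construction of $\Phi$ is the ``lurking isometry'' argument of operator theory \cite{AM}.

\section{Preliminaries}\label{sec-prelim}

In \S\S\ref{sec-prelim}--\ref{sec-proofs}, $f$ is a full immersion of codimension $\mu<n$, $N=n+\mu+1$, and $g$ is an immersion of codimension $d$.

We use the following standard facts (see \cite{BER}). The manifold $M$ is strictly pseudoconvex, and a CR-function which vanishes on a nonempty open set vanishes on $M$. Locally we may regard $M$ as a hypersurface in $\C^{n+1}$ and extend CR-functions smoothly so that their Taylor series at points of $M$ are holomorphic. By transversality, $\rho_f=\|f\|^2-1$ and $\rho_g=\|g\|^2-1$ are defining functions of $M$, both with positive Levi form. Thus $\rho_g=A\rho_f$ with $A$ smooth and positive. We write $A_p$ for the Taylor series of $A$ at $p\in M$.

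The \emph{rank} of a formal series in $(Z,\bar Z)$ is the rank of its matrix of coefficients. It is unchanged by formal holomorphic changes of coordinates and by multiplication by $|u|^2$ for a holomorphic unit $u$. It does not increase when we pass to the lowest weighted homogeneous part, as one sees by rescaling. If $\|u\|^2=\|v\|^2$ for vectors of formal holomorphic series, then their Taylor coefficients have the same Gram matrix. Hence $v=Ju$ for a linear isometry $J$ defined on the span of the coefficients of $u$, and the components of $u$ and of $v$ span the same space.

Let $Q_p=\{\rho_f(Z,\bar p)=0\}=\{\rho_g(Z,\bar p)=0\}$ be the formal Segre variety at $p$. On $Q_p$ we have $\rho_f=\|f-f(p)\|^2$, and $f-f(p)$ takes values in $f(p)^\perp\cong\C^{n+\mu}$. The same holds for $g$. Choose unitary coordinates in $f(p)^\perp$ and formal coordinates $z\in\C^n$ on $Q_p$ so that $F:=f-f(p)=(z,\phi(z))$ with $\phi=O(|z|^2)$. Denoting $A_p|_{Q_p}$ by $A(z,\bar z)$, put
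$$P=\frac{A(z,\bar z)A(0,0)}{A(z,0)A(0,\bar z)},\qquad G=\frac{\sqrt{A(0,0)}}{A(z,0)}\,(g-g(p)).$$
Then
\begin{equation}\label{basic}
\|G\|^2=P\,\|F\|^2,\qquad P(z,0)=1.
\end{equation}
The terms linear in $\bar z$ show that, in suitable unitary coordinates on $g(p)^\perp$,
\begin{equation}\label{normal}
F=(z,\phi),\qquad G=(z,\psi),\qquad \phi,\psi=O(|z|^2),
\end{equation}
where $\phi$ has $\mu$ components and $\psi$ has $d$.

Let $H$ be the part of $P$ of bidegree $(1,1)$. It is the restriction of $\partial\bar\partial\log A$ to $T^{1,0}_pM$. The quadratic parts $\phi_2,\psi_2$, which we also view as symmetric bilinear maps, satisfy
\begin{equation}\label{gauss}
\|\psi_2(z)\|^2-\|\phi_2(z)\|^2=H(z,\bar z)\|z\|^2.
\end{equation}
This is the difference of the Gauss equations of \cite{EHZ1} for $g$ and $f$.

The number $s(p)$ of independent linear relations among the components of $\phi$ is the degeneracy of $f$ at $p$ in the sense of \cite{EHZ1}. Theorem 2.2 of that paper states that if $s=\min s(p)$ and $\mu-s<n$, then the image of $f$ lies in an affine plane of codimension $s$. Since $f$ is full on every open set, it follows that \emph{the components of $\phi$ are linearly independent for $p$ in a dense open subset of $M$}.

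Call $p$ \emph{good} if every polynomial in the components of $f$ and $g$ whose Taylor series at $p$ vanishes is zero on $M$.

\begin{Lem}\label{good}
Good points are dense in $M$.
\end{Lem}

\begin{proof}
Let $\mathcal W$ be a finite-dimensional space of smooth CR-functions, and let $\mathcal W_p$ consist of those that are flat at $p$. The function $\dim\mathcal W_p$ is upper semicontinuous, hence locally constant on a dense open set. On that set $\mathcal W_p$ is locally the kernel of a jet map of fixed order and constant rank, so it forms a smooth subbundle of the trivial bundle with fibre $\mathcal W$. Differentiating the equations which express flatness, we see that every derivative of a section is again a section. So $\mathcal W_p$ is locally constant. Its elements vanish on an open set, whence $\mathcal W_p=0$. Now apply Baire's theorem to the spaces of polynomials in $f,g$ of bounded degree.
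\end{proof}

\begin{Lem}\label{Hzero}
If $d\le n^2$ and $H$ vanishes at all points near $p$, then $A_p=|u|^2$ for a formal holomorphic series $u$.
\end{Lem}

\begin{proof}
Let $\vartheta$ be a contact form and $\omega$ the pullback of $\partial\bar\partial\log A$ to $M$. By assumption $\omega=\vartheta\wedge\sigma$ for a $1$-form $\sigma$. Since $d\omega=0$, we have $d\vartheta\wedge\sigma=0$ on $\ker\vartheta$. As $n\ge2$, this gives $\sigma=0$ on $\ker\vartheta$, so $\omega=0$.

The pullback of $\partial\log A$ is therefore locally the differential of a function $\varphi$, which is CR. Extend $\varphi$ as above. A $(1,0)$-covector is determined by its restriction to $TM$, so $\log A-2\re\varphi$ has zero differential along $M$. After adding a constant to $\varphi$, we get
$$R:=|e^{-\varphi}|^2\rho_g-\rho_f=O(\rho_f^3).$$
If $R$ is not flat along $M$, then $R=c\rho_f^l$ with $l\ge3$ and $c(q)\ne0$ for some $q\in M$. Choose coordinates $(z,w)$ at $q$, of weights $1$ and $2$, in which
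\begin{equation}\label{model}
\rho_f=w+\bar w+\|z\|^2+\text{terms of higher weight}.
\end{equation}
The lowest part of $R$ is $c(q)(w+\bar w+\|z\|^2)^l$. Its rank is $\binom{n+1+l}{l}\ge\binom{n+4}3>n^2+3n+3$. But by its definition $R$ has rank at most $2n+4+\mu+d\le n^2+3n+3$. Hence $R$ is flat, and $A_p=|e^\varphi|^2$.
\end{proof}

\begin{Lem}\label{lift}
Let $r\le n-1$. If $P$ has rank at most $r$ at all points near $p$, then $A_p$ has rank at most $r$.
\end{Lem}

\begin{proof}
Use coordinates \eqref{model} at $p$ and write $\rho=\rho_f$. For $q$ near $p$, parametrize $Q_q$ by $z-z(q)$. The Taylor coefficients of $A_q|_{Q_q}$ are universal polynomials in $1/\rho_w$, $1/\rho_{\bar w}$ and the derivatives of $A$ and $\rho$ at $q$. The minors of order $r+1$ of this coefficient matrix vanish on $M$, so their Taylor series at $p$ vanish modulo $\rho$. By the Cauchy--Binet formula, the series
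$$\Delta=\det\big(A_p(Z_i,\zeta_l)\big)_{1\le i,l\le r+1}$$
therefore vanishes on the formal manifold
\begin{equation}\label{config}
\rho(Z_0,\zeta_0)=\rho(Z_i,\zeta_0)=\rho(Z_0,\zeta_l)=0,\qquad1\le i,l\le r+1.
\end{equation}
If $\Delta\neq0$, its lowest weighted part vanishes on the corresponding manifold for the model $\rho(Z,\zeta)=w+t+z\cdot\chi$, where $\zeta=(\chi,t)$.

In the model, fix general $Z_i,\zeta_l$ for $i,l\ge1$. The last two groups of equations confine $\zeta_0$ and $Z_0$ to affine spaces of dimension $n-r\ge1$ with general directions. On their product $\rho(Z_0,\zeta_0)$ has a nonzero quadratic part, so it has a zero. Thus \eqref{config} is solvable for general $Z_i,\zeta_l$, and the lowest part of $\Delta$ vanishes identically. Hence $\Delta=0$, which is the assertion.
\end{proof}

\section{Finite rank along Segre varieties}\label{sec-rank}

For nonzero vectors $u,v$ of formal series, let $X(u,v)$ be the subvariety of a product of two projective spaces defined by all bihomogeneous polynomials that annihilate $(u,v)$. It is irreducible, since formal series form an integral domain. It contains $X(u_0,v_0)$, where $u_0,v_0$ are the lowest homogeneous parts of $u,v$ for any choice of positive weights. We define $X(v)$ for a single vector in the same way.

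\begin{Pro}\label{finite}
If \eqref{basic} and \eqref{normal} hold with $\mu<n$, then $P$ has finite rank.
\end{Pro}

\begin{proof}
Replace $\bar z$ by an independent variable $\chi$, and let $Y=X(\bar F(\chi))\subset\PP^{n+\mu-1}$. Let $\Lambda$ be the linear space on which the first $n$ coordinates vanish. The variety $Y$ contains $\PP(\C^n\times0)$. Either it equals this space and misses $\Lambda$, or $\dim Y\ge n\ge\dim\Lambda+2$. In both cases \emph{no divisor of $Y$ lies in $\Lambda$}.

The function field $K$ of $Y$ is the subfield of $\mathbb K=\operatorname{Frac}\C[[\chi]]$ generated by the elements $y_i=\bar F_i(\chi)/\chi_1$. Put
$$\ell=\sum y_iF_i(z)\in K[[z]],$$
and let $\mathcal G\subset\C[[z]]$ be the span of the components of $G$. Since $y_1=1$, the equation $\ell=0$ can be solved for $z_1$ over $K$. So divisibility by $\ell$ in $\mathbb K[[z]]$ is a system of linear conditions on $\mathcal G\otimes\mathbb K$ with coefficients in $K$. Its solution space has a basis $q_1\ell,\dots,q_e\ell\in\mathcal G\otimes K$, with $q_j\in K[[z]]$.

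On the normalization $\tilde Y$ of $Y$, choose an effective Weil divisor $D$ which bounds the poles of the finitely many coordinates of these basis vectors. We claim that $D$ also bounds the poles of all Taylor coefficients of the $q_j$.

Let $\nu$ be the valuation of a prime divisor of $\tilde Y$, and $\mathcal O$ its valuation ring. By the first paragraph, $\min_i\nu(y_i)$ is attained at some $i\le n$, and $\nu(y_i)\le\nu(y_1)=0$. The series $\ell/y_i$ lies in $\mathcal O[[z]]$, has no constant term, and has coefficient $1$ at $z_i$. It can therefore replace $z_i$ as a coordinate over $\mathcal O$. Consequently, if all coefficients of $q_j\ell$ have valuation at least $c$, then so do those of $y_iq_j$, and hence those of $q_j$. This proves the claim.

The rational functions with poles bounded by $D$ form a finite-dimensional complex vector space. So all $q_j$ lie in $\mathcal V\otimes K$ for a finite-dimensional space $\mathcal V\subset\C[[z]]$. By \eqref{basic}, $\chi_1P\ell=G(z)\cdot\bar G(\chi)$ belongs to the solution space above. Hence $P\in\mathcal V\otimes\mathbb K$, and the coefficient of each monomial $\chi^I$ in $P$ lies in $\mathcal V$.
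\end{proof}

\section{An associated projective variety; sums of squares}\label{sec-var}

Let $r$ be the rank of $P$. Since $P(z,0)=1$, we can write $P=(h,h)$, where $h=(1,h_1,\dots,h_{r-1})$ has linearly independent components, $h(0)=e_0:=(1,0,\dots,0)$, and
$$(a,b)=a_0\bar b_0+\sum_{i\ge1}\varepsilon_ia_i\bar b_i,\qquad\varepsilon_i=\pm1.$$
We want to show that this form is positive definite and that $r$ is small.

Put $X=X(h,F)\subset\PP^{r-1}\times\PP^{n+\mu-1}$. We write its points as $x=([a_x],[\xi_x])$. Let $B$ be its first projection, which spans $\PP^{r-1}$, and set
$$m=\dim X,\qquad\kappa=\dim B.$$
The variety $X$ contains $\{[e_0]\}\times\PP(\C^n\times0)$. So its second projection has dimension at least $n-1$. If $r\ge2$, then $\kappa\ge1$ and $m\ge n$.

Let $E\subset\C^r\otimes\C^{n+\mu}$ be the span of the vectors $a_x\otimes\xi_x$, or equivalently of the Taylor coefficients of $h\otimes F$. Give $E$ the tensor product of $(\cdot,\cdot)$ and the standard form $\langle\cdot,\cdot\rangle$. By \eqref{basic}, the coefficients of $h\otimes F$ and of $G$ have the same Gram matrix. Since $\C^{n+d}$ is positive definite, there is a linear map $T\colon E\to\C^{n+d}$ which preserves the forms and satisfies $T(h\otimes F)=G$. We write
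$$G(x):=T(a_x\otimes\xi_x)=(a_0\xi_1,\dots,a_0\xi_n,\psi(x)),$$
so that
\begin{equation}\label{gram}
\langle G(x),G(y)\rangle=(a_x,a_y)\,\langle\xi_x,\xi_y\rangle.
\end{equation}

\begin{Lem}\label{pos}
{\rm(i)} If $0\ne c\otimes\xi\in E$, then $T(c\otimes\xi)\ne0$ and $(c,c)>0$. In particular, $G\colon X\to\PP^{n+d-1}$ is a finite morphism.

{\rm(ii)} If $\gamma$ is a nonconstant formal curve through $0\in\C^n$ with $\psi\circ\gamma=0$, then $h\circ\gamma=e_0$.
\end{Lem}

\begin{proof}
(i) If $T(c\otimes\xi)=0$, then $(a_y,c)\langle\xi_y,\xi\rangle=0$ for all $y\in X$. The first factor is not identically zero, because $B$ spans. Neither is the second, because $\xi$ lies in the span of the $\xi_y$. This contradicts the irreducibility of $X$. Hence $(c,c)\|\xi\|^2=\|T(c\otimes\xi)\|^2>0$. The map $G$ is thus a linear projection of the Segre image of $X$ from a centre disjoint from it, so it is finite.

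(ii) On $X(h\circ\gamma,F\circ\gamma)\subset X$ we have $\psi=0$, so $a_0$ has no zero there, by (i). The first projection of this variety lies in an affine chart and is therefore a point.
\end{proof}

Let $\alpha,\beta$ be the hyperplane classes of the two factors. We shall use two facts about them. First,
\begin{equation}\label{inter}
\alpha^i\beta^l(\alpha+\beta)^{m-i-l}\cdot X>0\quad\text{if } i\le\kappa,\ l\le n-1,\ i+l\le m.
\end{equation}
Indeed, at a general point of $X$ the two Fubini--Study forms are semipositive, have ranks $\kappa$ and at least $n-1$, and have positive definite sum. Diagonalizing them simultaneously shows that the integrand representing \eqref{inter} is positive there.

Second, let $\Sigma\subset X$ be irreducible and let $\delta$ be a product of the classes $\alpha,\beta,\alpha+\beta$ with $\alpha\delta\cdot\Sigma>0$. Then the zero set in $\Sigma$ of any linear form in $a$ contains an irreducible divisor $\Sigma'$ with $\delta\cdot\Sigma'>0$. (If the form vanishes on $\Sigma$, use another one.) The same holds for $\beta$ and linear forms in $\xi$. We refer to this as \emph{cutting}.

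\begin{Lem}\label{terr}
If $\kappa\ge k+1$ and $2k+1\le n$, then $d\ge(k+1)(n-k)$.
\end{Lem}

\begin{proof}
We construct irreducible varieties $\{a_0=0\}\supset\Sigma_0\supset\dots\supset\Sigma_k$ in $X$ with
$$\dim\Sigma_i=m-1-2i,\qquad(\alpha\beta)^{k-i}(\alpha+\beta)^{m-1-2k}\cdot\Sigma_i>0.$$
We get $\Sigma_0$ from \eqref{inter} by cutting with $a_0$. Given $\Sigma_i$, choose a general point $x\in\Sigma_i$. Let $T_i\subset0\times\C^d$ be spanned by $G(x)$ and the first derivatives of $G|_{\Sigma_i}$ at $x$. Since $G$ is finite, $\dim T_i=m-2i$. If $i<k$, cut twice to obtain
$$\Sigma_{i+1}\subset\{y\in\Sigma_i:(a_y,a_x)=\langle\xi_y,\xi_x\rangle=0\}.$$
For $y\in\Sigma_{i+1}$ both factors in \eqref{gram} vanish at $x$. By the product rule, $G(y)\perp T_i$. So $T_0,\dots,T_k$ are mutually orthogonal, and $d\ge\sum_{i=0}^k(m-2i)=(k+1)(m-k)$.
\end{proof}

\begin{Pro}\label{sos}
Suppose that $k\mu+k(k+1)/2\le n$, that $\kappa\le k$, and that $d\le(k+1)(n-k)+1$. Then $r\le k+1$ and the form $(\cdot,\cdot)$ is positive definite.
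\end{Pro}

\begin{proof}
We may assume $r\ge2$. For $[b]\in B$ let $V_b=\{\xi:b\otimes\xi\in E\}$. Every fibre of $X\to B$ has dimension at least $m-\kappa$, so $\dim V_b\ge n+1-\kappa$.

First, there are no $k+2$ linearly independent points $b_i$ of $B$ whose span is positive definite. Otherwise $T$ would be injective on $\bigoplus b_i\otimes V_{b_i}$. This would give $n+d\ge(k+2)(n+1-k)$, that is, $d\ge(k+1)(n-k)+2$. It therefore suffices to prove that the form is positive definite.

Put $l=k+2-\kappa\geq 2$. Each $V_b$ has codimension at most $\mu+\kappa-1$ in $\C^{n+\mu}$. Since $l(\kappa-1)<k(k+1)/2$, we have
$$l(\mu+\kappa-1)<(k+1)\mu+\tfrac12k(k+1)\le n+\mu.$$
Hence any $l$ of the spaces $V_b$ have a common nonzero vector. So the span of any $l$ points of $B$ lies in
$$\mathcal C=\{[c]\in\PP^{r-1}:c\otimes\xi\in E\text{ for some }\xi\ne0\}.$$
The set $\mathcal C$ is closed, and $(c,c)>0$ on $\mathcal C$ by Lemma~\ref{pos}. If $r\le l$ we are done.

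Otherwise let $S$ be the span of $l-1$ general points of $B$. It is positive definite. Let $B'\subset\PP(S^\perp)$ be the closure of the orthogonal projection of $B\setminus\PP(S)$. Then $B'\subset\mathcal C$. Projecting a variety from a general one of its points preserves its dimension unless the variety is linear. So either $B'=\PP(S^\perp)$, and the form is positive definite, or $\dim B'=\kappa$.

In the latter case, successive hyperplane sections give $\kappa+1$ mutually orthogonal points of $B'$. They are independent and their span is positive definite. Both properties persist when we move these points slightly, so we may take them to be projections of points of $B$. Together with the points spanning $S$, we obtain $l+\kappa=k+2$ points of the kind excluded above.
\end{proof}

\begin{Lem}\label{count}
Suppose that the form is positive definite, that $r=j+1\ge2$, and that the components of $\phi$ are linearly independent. Then $d\ge jn+\mu-j(j-1)/2$.
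\end{Lem}

\begin{proof}
We have $\|\psi\|^2=\|\phi\|^2+\sum_{i\ge1}|h_i|^2\|F\|^2$. So the span of the components of $\psi$ contains all products $h_iF_l$ with $i\ge1$. Order monomials by degree and then lexicographically, and call the smallest monomial of a series its initial monomial.

The span of $h_1,\dots,h_j$ has $j$ initial monomials $z^{I_1}<\dots<z^{I_j}$. Any two of the sets $\{z^{I_i}z_1,\dots,z^{I_i}z_n\}$ share at most one element, so their union has at least $jn-j(j-1)/2$ elements. Multiplying $z^{I_j}$ by the initial monomials of the span of the components of $\phi$ gives $\mu$ further monomials, of higher degree. All these are initial monomials of the span of the components of $\psi$.
\end{proof}

\section{The limiting codimension $d=2n-2$}\label{sec-limit}

For $k=1$, Lemma~\ref{terr} misses the value $d=2n-2$, which occurs in Theorems~\ref{main} and~\ref{class}. To reach it we use the freedom to move the base point. Let
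$$\mathcal N_p=\{\eta\in\C^n:\psi_2(\eta,\cdot)=0\}.$$

\begin{Lem}\label{null}
If $\dim\mathcal N_q$ is constant for $q$ near $p$ and $H\ne0$ at $p$, then $\mathcal N_p=0$.
\end{Lem}

\begin{proof}
Let $L_1,\dots,L_n$ be a frame of $T^{1,0}M$. Up to a unit factor, $\psi$ is the component $g^\perp$ of $(g-g(p))|_{Q_p}$ orthogonal to $L_1g(p),\dots,L_ng(p)$. Thus $\mathcal N_q$ is the kernel at $q$ of
$$\eta\mapsto\Big(\sum_i\eta_iL_iL_lg\wedge L_1g\wedge\dots\wedge L_ng\Big)_{1\le l\le n}.$$
This matrix has constant rank near $p$. Take Taylor series at $p$ and set $\bar Z=\bar p$. The $L_i$ become a frame on $Q_p$, and we obtain a matrix over $\C[[z]]$ whose generic rank equals its rank at $0$.

Suppose that $0\ne\eta\in\mathcal N_p$. Then $\eta$ extends to a formal vector field in the kernel of this matrix. Along its integral curve $\gamma$ through $0$, the vectors $L_lg^\perp$ satisfy a homogeneous linear system of differential equations with zero initial values. Hence they vanish, and $\psi\circ\gamma=0$. Lemma~\ref{pos}(ii) gives $dh(0)\eta=0$, so $\eta$ lies in the kernel of $H$.

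Put $z=\eta+t\zeta$ in \eqref{gauss}. The coefficient of $|t|^2$ gives
$$H(\zeta,\bar\zeta)\|\eta\|^2=-4\|\phi_2(\eta,\zeta)\|^2.$$
So $-H=\sum|\ell_i|^2$ for linear forms $\ell_i$, with $\ell_1\ne0$, and $\|\phi_2\|^2=\|\psi_2\|^2+\sum|\ell_i|^2\|z\|^2$. The span of the $\mu$ components of $\phi_2$ then contains $\ell_1z_1,\dots,\ell_1z_n$. This contradicts $\mu<n$.
\end{proof}

\begin{Pro}\label{limit}
If $\mathcal N_p=0$ and $\kappa\ge2$, then $d\ge2n-1$.
\end{Pro}

\begin{proof}
\emph{Step 1.} Suppose that the rational map $\psi\colon X\dashrightarrow\PP^{d-1}$ has image of dimension at least $n$. At a general point $x$, the vector $\psi(x)$ and its first derivatives span a space $T_0$ of dimension at least $n+1$. For $n=2$ this proves the assertion. For $n\ge3$, by \eqref{inter} and cutting, the set
$$\{y\in X:a_{y,0}=(a_y,a_x)=\langle\xi_y,\xi_x\rangle=0\}$$
is nonempty of dimension at least $n-3$. On this set $G=(0,\psi)$ is finite, and $\psi(y)\perp T_0$ by \eqref{gram}. So $d\ge(n+1)+(n-2)=2n-1$.

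We may therefore assume that $\psi(X)$ has dimension at most $n-1$. Since $\psi$ is finite on the divisor $\{a_0=0\}$, it follows that $m=n$. By \eqref{inter} and cutting, this divisor has a component $\Sigma$ with $\beta^{n-1}\cdot\Sigma>0$. Comparing dimensions, we see that $\psi(\Sigma)$ is the closure of $\psi(X)$.

\emph{Step 2.} Let $U$ and $V$ be the spans of the vectors $a_y$ and $\xi_y$, respectively, for $y\in\Sigma$. We show that orthogonal projection onto $U$ and $V$ maps $X$ to $\Sigma$.

For $x\in X$ with $\psi(x)\ne0$, consider the section
$$y\mapsto\langle\psi(y),\psi(x)\rangle=(a_y,a_x)\langle\xi_y,\xi_x\rangle$$
of $\mathcal O_\Sigma(1,1)$. It is nonzero, because $[\psi(x)]\in\psi(\Sigma)$. Its two factors define a point $\sigma(x)\in\PP(U^*)\times\PP(V^*)$, and $\sigma$ is the conjugate of a rational map. Since $\Sigma$ is irreducible, the multiplication map
$$\PP(U^*)\times\PP(V^*)\to\PP H^0(\Sigma,\mathcal O(1,1))$$
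is everywhere defined, hence finite. So the image of $\sigma$ and its closed subset $\sigma(\Sigma)$ both have dimension $n-1$, and they coincide.

Thus for each such $x$ there is $x'\in\Sigma$ with $a_x-a_{x'}\perp U$ and $\xi_x-\xi_{x'}\perp V$, for suitable representatives. Moreover $\psi(x)=\psi(x')$, since the difference lies in the span of $\psi(\Sigma)$ and is orthogonal to it. As the $a_x$ span $\C^r$, we get $\C^r=U\oplus U^\perp$. Let $\pi_U,\pi_V$ be the orthogonal projections. By continuity,
\begin{equation}\label{proj}
(0,\psi(x))=T(\pi_Ua_x\otimes\pi_V\xi_x)\quad\text{for all }x\in X.
\end{equation}
The formal maps $u=\pi_Uh$ and $v=\pi_VF$ therefore satisfy
$$X(u,v)=\Sigma,\qquad(0,\psi)=T(u\otimes v).$$
Both vanish at $0$, since $e_0\perp U$. By \eqref{proj} and Lemma~\ref{pos}(i), $a_0$ and $\pi_Ua$ have no common zero on $B$. Hence $\dim U\ge\kappa\ge2$.

\emph{Step 3.} We claim that the first projection of $\Sigma$ is all of $\PP(U)$. It suffices to find an $(n-1)$-dimensional subvariety of $\Sigma$ whose first projection is a linear space. Let $u_1,v_1$ be the linear parts of $u,v$, and let $s,t$ be their ranks. We have $(0,\psi_2)=T(u_1\otimes v_1)$ and $\mathcal N_p=0$. So $s,t\ge1$ and $\ker u_1\cap\ker v_1=0$, whence $s+t\ge n$.

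If $s+t>n$, some nonzero linear form factors through both $u_1$ and $v_1$. The map $[z]\mapsto([u_1(z)],[v_1(z)])$ is injective where this form is nonzero. So $X(u_1,v_1)$ is the required subvariety.

If $s+t=n$, choose bases of $U,V$ and formal coordinates $(z',z'')\in\C^s\times\C^t$ in which
$$u=(z',u^*),\qquad v=(z'',v^*),$$
with $u^*,v^*$ of order at least two. If $v^*(z',0)\equiv0$, then $\psi$ vanishes on $\{z''=0\}$. By Lemma~\ref{pos}(ii), $u$ then vanishes along every curve in $\{z''=0\}$, which is absurd. So $v^*(z',0)$ has a nonzero lowest part $v_e(z')$, of some degree $e\ge2$. Give $z'$ weight $1$ and $z''$ weight $e$. The lowest parts of $u$ and $v$ are then $(z',0)$ and $(z'',v_e(z'))$. The variety they define maps onto a linear space $\PP^{s-1}$ with general fibre of dimension $t$. This proves the claim.

\emph{Step 4.} By Step 3 and Lemma~\ref{pos}(i), $U$ is positive definite. So $T$ is injective on $E\cap(U\otimes V)$, and $d$ is at least the dimension of the space $U^*\cdot V^*\subset H^0(\Sigma,\mathcal O(1,1))$ spanned by products.

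Let $y\in\Sigma$ be general. Since $\beta^{n-1}\cdot\Sigma>0$, the $1$-jets at $y$ of the elements of $V^*$ span a space of dimension $n$. Choose nonzero $\ell_0,\ell_1\in U^*$ with $\ell_0(y)\ne0$ and $\ell_1(y)=0$. The $1$-jet map has rank $n$ on $\ell_0V^*$. On $\ell_1V^*$, which has dimension at least $n$, it has rank at most one, so its kernel has dimension at least $n-1$. Hence $d\ge\dim U^*\cdot V^*\ge2n-1$.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{class} and \ref{factor}}\label{sec-proofs}

\begin{Pro}\label{summary}
Assume one of the following:
\begin{enumerate}
\item[(a)] $k=1$, $\mu<n$, $d\le2n-2$, and $(n,\mu,d)\ne(2,0,2)$;
\item[(b)] $k\ge1$, $k\mu+k(k+1)/2\le n$, $2k+1\le n$, and $d<(k+1)(n-k)$.
\end{enumerate}
Then there are $j\le k$ and a rational proper map $\Phi\colon\B^N\to\B^{(j+1)N}$ of degree at most $j+1$ such that $g$ is equivalent to $\Phi\circ f$. If $j\ge1$, then $n\ge3$ and $d\ge jn+\mu-j(j-1)/2$.
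\end{Pro}

\begin{proof}
We first find a good point $p$ at which $A_p$ is a sum of $r=j+1$ squares. Work in a small open piece of $M$. If $H\equiv0$ there, Lemmas~\ref{good} and~\ref{Hzero} give such a point with $j=0$.

Otherwise shrink the piece so that $H\ne0$, $\dim\mathcal N_q$ is constant, and the components of $\phi$ are independent. At each of its points $\kappa\le k$. In case (a) this follows from Lemma~\ref{null} and Proposition~\ref{limit}, and in case (b) from Lemma~\ref{terr}. By Proposition~\ref{sos}, $P$ is everywhere a sum of at most $k+1$ squares. Its maximal rank $r=j+1$ is attained on an open set, in which we choose a good point $p$.

If $j\ge1$, Lemma~\ref{count} gives the bound on $d$. For $n=2$ this bound would force $(\mu,d)=(0,2)$, so then $j=0$. For $n\ge3$ we have $k+1\le n-1$. In all cases $r\le n-1$, and by Lemma~\ref{lift} the rank of $A_p$ is at most $r$. The restriction of $A_p$ to $Q_p$ already has $r$ positive squares. Hence $A_p=\|\lambda\|^2$ for a formal map $\lambda$ with $r$ linearly independent components.

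We now construct $\Phi$. The identity $\rho_g=A\rho_f$ reads
$$\|\lambda\otimes f\|^2+1=\|\lambda\|^2+\|g\|^2.$$
After appending enough zero components to $g$, we therefore have a linear isometry $J\colon(\C^r\otimes\C^N)\oplus\C\to\C^r\oplus\C^{N'}$ with $J(\lambda\otimes f,1)=(\lambda,g)$. Write
$$J(c\otimes Z,t)=\big(R(Z)c+tb,\ S(Z)c+tb'\big),$$
where the matrices $R(Z),S(Z)$ are linear in $Z\in\C^N$.

The matrix $I-R(Z)$ is invertible for $\|Z\|\le1$. Indeed, suppose that $R(Z)c=c\ne0$. Then $\|Z\|=1$ and $J(c\otimes Z,0)=(c,0)$. Pairing with $J(\lambda\otimes f,1)$ gives $\langle\lambda,c\rangle\langle f,Z\rangle=\langle\lambda,c\rangle$, so $\langle f,Z\rangle\equiv1$. This forces $Z=f(p)$ and $\rho_f(\cdot,\bar p)\equiv0$, contrary to transversality.

Put $\Lambda(Z)=(I-R(Z))^{-1}b$ and $\Phi(Z)=S(Z)\Lambda(Z)+b'$. Then $J(\Lambda\otimes Z,1)=(\Lambda,\Phi)$, so
$$\|\Phi(Z)\|^2-1=\|\Lambda(Z)\|^2(\|Z\|^2-1).$$
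As formal series at $p$ we have $\lambda=\Lambda\circ f$ and $g=\Phi\circ f$. In particular $b\ne0$, so $\Lambda$ has no zero and $\Phi$ is a proper map between balls. By Cramer's rule its degree is at most $r$. After multiplication by $\det(I-R(f))$, the identity $g=\Phi\circ f$ is polynomial in $f$ and $g$. Since $p$ is good, it holds on all of $M$.

Finally, the image of $\Phi$ lies in an affine space of dimension at most $rN$. An automorphism of the target moves it into $\B^{rN}\times0$ without changing the degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $d<n+\mu\le2n-1$, case (a) of Proposition~\ref{summary} applies. The value $j=1$ would give $d\ge n+\mu$. So $j=0$, and $\Phi$ is a proper linear fractional self-map of $\B^N$, that is, an automorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
Suppose first that $(n,\mu,d)\ne(2,0,2)$, and apply case (a). If $j=0$, take $\theta=0$. If $j=1$, then $N\ge4$. Hamada's theorem \cite{Ha} states that for $N\ge4$ every rational proper map $\B^N\to\B^{2N}$ equals some $W_\theta$ up to automorphisms of source and target. This gives the assertion.

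If $(n,\mu,d)=(2,0,2)$, then $g\circ f^{-1}$ is locally a nonconstant smooth CR-map between the spheres of $\C^3$ and $\C^5$. By \cite{Fo,CS} it extends to a rational proper map $\B^3\to\B^5$, holomorphic across the boundary. By \cite{HJ}, every such map $\B^N\to\B^{2N-1}$ with $N\ge3$ is, up to automorphisms, the linear or the Whitney map. Unique continuation on $M$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{factor}]
If $n\le2k$ and $k\ge2$, then $(k+1)(n-k)\le k(n-k+1)$, and we may replace $k$ by $k-1$. Repeating this, we arrive at case (b) of Proposition~\ref{summary}, or at $k=1$, $n=2$, $d\le1$, which falls under (a). The proposition gives $\Phi$ and the lower bound in \eqref{range}, which is obvious for $j=0$. If $g$ is full, then $n+d+1\le(j+1)N$, which is the upper bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gaps}]
If the interval contains an integer $d$, then $k\mu+k(k+1)/2<n$. As $\mu\ge1$, this gives $n>k(k+3)/2$, whence $kn-k(k-1)/2<(k+1)(n-k)$. So Theorem~\ref{factor} applies to any full immersion of codimension $d$. The upper bound in \eqref{range} excludes $j\le k-1$, and the lower bound excludes $j=k$.
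\end{proof}

\section{Examples}\label{sec-ex}

We first show that Theorem~\ref{main} fails for $\mu=n$, even when $d=\mu$ is the least codimension of an immersion of $M$.

\begin{Ex}\label{ex-ell}
Let $s,c,\delta$ denote the Jacobi functions $\sn w$, $\operatorname{cn}w$, $\operatorname{dn}w$ for a modulus in $(0,1)$. Let $M$ be a small connected neighbourhood of $0$ in
$$\{(z,w)\in\C^n\times\C:\|z\|^2=\sn(w+\bar w)\}.$$
One form of the addition theorem reads
$$\sn(w+\bar w)=\frac{2\re(sc\bar\delta)}{|c|^2+|s\delta|^2}.$$
So $f=(cz/\delta,\,sz,\,sc/\delta)$ immerses $M$ into $\{\|Z'\|^2=2\re Z_{2n+1}\}\subset\C^{2n+1}$, which is the sphere minus a point. The codimension is $n$. The same holds for $f_t(z,w)=f(z,w+it)$, for small real $t$.

Put $a=s\delta/c$. If $f_t$ and $f_{t'}$ are equivalent, the quotient of their defining functions is the squared modulus of a holomorphic function. Then
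$$\log(1+|a(w+it)|^2)-\log(1+|a(w+it')|^2)$$
is harmonic, so the real-analytic function $|a'|^2/(1+|a|^2)^2$ on $\C$ has period $i(t-t')$. Its zero set is the critical set of a nonconstant elliptic function, which is nonempty and discrete. For small $t,t'$ this forces $t=t'$.

Next, $M$ is not locally spherical. Near a small $w_0>0$, multiply $z$ by a holomorphic unit in $w$ and change the coordinate $w$, so that the equation becomes
$$\|z\|^2=1-|w|^2+b|w|^4+O(|w|^5).$$
Let $R$ denote the right-hand side of the equation. These operations preserve the nonvanishing of $\det(\partial_w^i\partial_{\bar w}^lR)_{0\le i,l\le2}$. So $b\ne0$ exactly when the Wronskian of $\sn,\sn',\sn''$ is nonzero at $2w_0$. This holds for general $w_0$, because the three functions have poles of different orders. At points with $w=0$ in the new coordinates, the Chern--Moser tensor \cite{CM} is a nonzero multiple of the traceless part of $b|w|^4$. It does not vanish, since $n\ge2$.

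Thus $M$ has no immersion of codimension $0$. Nor has it a full immersion of codimension $\mu$ with $1\le\mu<n$, since Theorem~\ref{main} would then make all the $f_t$ equivalent.
\end{Ex}

Finally, the bounds on $d$ in Theorems~\ref{class} and~\ref{factor} cannot be dropped.

\begin{Ex}\label{ex-more}
Let $f$ be the identity map of the sphere in $\C^{n+1}$. Put $\sigma=|Z_1|^2+|Z_2|^2$ and $Z'=(Z_3,\dots,Z_{n+1})$. The identity
$$(1+\sigma)(\|Z\|^2-1)=\sigma^2+(1+\sigma)\|Z'\|^2-1$$
defines the well-known generalized Whitney map of codimension $2n-1$. Here $A$ has rank $3$, whereas $A$ has rank at most $2$ for all the maps in Theorem~\ref{class}.

Now let $f(z,w)=(z,w,w^2)$ and $M=\{\|f\|=1\}\subset\C^{n+1}$, so that $\mu=1$. With $\sigma=\|z\|^2+|w|^4$ we have
$$\tfrac12(2+\sigma-|w|^2)\,\rho_f=\tfrac12\big(\sigma^2+\|z\|^2+3|w|^2\big)-1.$$
The right-hand side is $\rho_g$ for an immersion $g$ of codimension $\binom{n+2}2$. At points with $w=0$, the form $H$ is negative on $\partial/\partial w$. On the other hand, \eqref{gauss} with $\phi=0$ shows that $H\ge0$ for maps between spheres. Pulling back by $f$, we get $H\ge0$ for every immersion equivalent to $\Phi\circ f$, where $\Phi$ is a rational proper map between balls. So $g$ admits no such factorization.
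\end{Ex}

\begin{thebibliography}{EHZ2}

\bibitem[AM]{AM} J. Agler and J. E. McCarthy, \emph{Pick Interpolation and Hilbert Function Spaces}, Amer. Math. Soc., 2002.

\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton Univ. Press, 1999.

\bibitem[CM]{CM} S. S. Chern and J. K. Moser, Real hypersurfaces in complex manifolds, \emph{Acta Math.} 133 (1974), 219--271.

\bibitem[CS]{CS} J. A. Cima and T. J. Suffridge, Boundary behavior of rational proper maps, \emph{Duke Math. J.} 60 (1990), 135--138.

\bibitem[D]{D} J. P. D'Angelo, Proper holomorphic maps between balls of different dimensions, \emph{Michigan Math. J.} 35 (1988), 83--90.

\bibitem[E]{E} P. Ebenfelt, Partial rigidity of degenerate CR embeddings into spheres, arXiv:1208.2731.

\bibitem[EHZ1]{EHZ1} P. Ebenfelt, X. Huang and D. Zaitsev, Rigidity of CR-immersions into spheres, \emph{Comm. Anal. Geom.} 12 (2004), 631--670.

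\bibitem[EHZ2]{EHZ2} P. Ebenfelt, X. Huang and D. Zaitsev, The equivalence problem and rigidity for hypersurfaces embedded into hyperquadrics, \emph{Amer. J. Math.} 127 (2005), 169--191.

\bibitem[EM]{EM} P. Ebenfelt and A. Minor, On CR embeddings of strictly pseudoconvex hypersurfaces into spheres in low dimensions, arXiv:1208.0947.

\bibitem[Fa]{Fa} J. J. Faran, The linearity of proper holomorphic maps between balls in the low codimension case, \emph{J. Differential Geom.} 24 (1986), 15--17.

\bibitem[Fo]{Fo} F. Forstneri\v c, Extending proper holomorphic mappings of positive codimension, \emph{Invent. Math.} 95 (1989), 31--62.

\bibitem[GN]{GN} Y. Gao and S.-C. Ng, A hyperplane restriction theorem for holomorphic mappings and its application for the gap conjecture, arXiv:2110.07673.

\bibitem[GH]{GH} D. Grundmeier and J. Halfpap Kacmarcik, An application of Macaulay's estimate to sums of squares problems in several complex variables, \emph{Proc. Amer. Math. Soc.} 143 (2015), 1411--1422.

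\bibitem[Ha]{Ha} H. Hamada, Rational proper holomorphic maps from $\B^n$ into $\B^{2n}$, \emph{Math. Ann.} 331 (2005), 693--711.

\bibitem[Hu]{Hu} X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, \emph{J. Differential Geom.} 51 (1999), 13--33.

\bibitem[HJ]{HJ} X. Huang and S. Ji, Mapping $\B^n$ into $\B^{2n-1}$, \emph{Invent. Math.} 145 (2001), 219--250.

\bibitem[HJX]{HJX} X. Huang, S. Ji and D. Xu, A new gap phenomenon for proper holomorphic mappings from $\B^n$ into $\B^N$, \emph{Math. Res. Lett.} 13 (2006), 515--529.

\bibitem[HJY]{HJY} X. Huang, S. Ji and W. Yin, On the third gap for proper holomorphic maps between balls, arXiv:1201.6440.

\bibitem[WYZ]{WYZ} Z. Wang, C. Yue and X. Zhou, A proof of Ebenfelt's weak SOS conjecture, arXiv:2609.27665.

\bibitem[We]{We} S. M. Webster, The rigidity of C-R hypersurfaces in a sphere, \emph{Indiana Univ. Math. J.} 28 (1979), 405--416.

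\end{thebibliography}

\end{document}
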